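\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\noi{\noindent}
\def\p{\vskip.2cm\noi}
\def\done{\hfill $\Box$}
\title{Locally checkable problems beyond round elimination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noi {\bf Abstract:}
\p A locally checkable problem on a regular tree is either solvable in $O(\log^* n)$ rounds of communication or needs $\Omega(\log n)$ rounds. The standard way to establish the second alternative is to relax the problem to a fixed point of round elimination. For problems without inputs it has been open whether this method always succeeds. We show that it fails for every degree $\Delta\geq 3$, and that so does every other sound method whose proofs can be checked mechanically: the problems without inputs that need $\Omega(\log n)$ rounds on $\Delta$-regular trees are not recursively enumerable. The argument plays what a node knows to a finite depth against what is true of its whole connected component. The main obstacle is that without inputs there seems to be nothing for a node to know. We overcome it by compelling any fast algorithm to write inputs of our choice into its own output. The same construction shows that, over any finitely generated group with a non-abelian free subgroup, one cannot decide whether the free part of the Bernoulli shift has a continuous equivariant map into a given subshift of finite type.

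\newpage
\section{Introduction}

\subsection{The problem with lower bounds}

We would like to know how one can prove that a task cannot be performed locally. The $n$ nodes of a tree have distinct identifiers, exchange messages with their neighbours for some number of rounds, and then choose labels from a finite set. A finite list specifies the labelled neighbourhoods that are allowed. These are the locally checkable problems of Naor and Stockmeyer (1995). Our trees are regular and unrooted, their leaves are unconstrained, and their nodes receive no inputs. Algorithms are deterministic unless we say otherwise.

\p Chang, Kopelowitz and Pettie (2019) proved that such a problem either can be solved in $O(\log^* n)$ rounds or needs $\Omega(\log n)$ rounds. The principal tool for proving the lower bound is the round elimination of Brandt (2019), an operation that turns a problem into one that is easier by exactly one round. If a problem can be relaxed to a non-trivial fixed point of this operation then it needs $\Omega(\log n)$ rounds. Does every problem that needs $\Omega(\log n)$ rounds have such a relaxation? This is the question of the {\em universality} of round elimination.

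\p Balliu, Brandt, Gabsdil, Olivetti and Suomela (2026) found fixed points for the homomorphism problems that had been the known obstacle to universality. They also showed that universality fails for problems with inputs, and they left the question open for problems without inputs.

\p We answer it in the negative for every degree $\Delta\geq 3$ (Theorem 2). The reason is Theorem 1: no algorithm can tell the problems of complexity $O(\log^* n)$ on $\Delta$-regular trees from those of complexity $\Theta(\log n)$. The decidability of this boundary was posed as an open problem by Balliu, Brandt, Chang, Olivetti, Studen\'y and Suomela (2022).

\subsection{Inputs and regularity}

Much of the classification of problems on trees is decidable. This holds for the complexities above $\log n$ (Chang and Pettie 2019, Chang 2020), and on rooted regular trees it holds for the lower complexities too (Balliu et al.\ 2021). The earlier negative result closest to ours is the recent paper arXiv:2612.12370. Answering a question of Grunau, Rozho\v{n} and Brandt (2022), it shows that solvability in constant time is undecidable on trees of maximum degree three, even without input labels.

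\p That statement leaves universality untouched, for two reasons. A problem that is not solvable in constant time may still be solvable in $O(\log^* n)$ rounds. Furthermore the shape of an irregular tree can encode any input. On a regular tree the only thing an adversary chooses is the identifiers, and the constraints of the problem cannot refer to them.

\subsection{Cells and finite levels}

One step of our argument resembles an idea of Simon (2011) about knowledge structures. He showed that a finitely generated set of formulas held in common knowledge, unless it determines a finite structure, is shared by a continuum of locally finite cells (connected components) and also by a continuum of uncountable ones. Points are built level by level. His {\em alienated extension} follows one fixed structure for a long stretch of levels and then continues in a different way. Formulas of small depth do not register the change, but it affects the cell to which the point belongs.

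\p A locally checkable problem is a single condition required to be common knowledge, and an algorithm is a function of a finite level of the knowledge of a node. We let a node make a claim about its cell, namely that the cell contains a point of a distinguished set. If no such point is in sight, we can follow the true structure for as many levels as the algorithm inspects and then continue so that the claim is false. The algorithm must therefore abstain from the claim at large distances. This gives a boundary condition whose distance is chosen by the algorithm and is not bounded by the size of the problem. We impose it on a locally finite tree that is an unfolding of the square grid, with each possibility replaced by many copies. It is the change beyond the inspected levels that resembles Simon's extension; none of his theorems is needed.

\p Several ingredients have earlier sources. The contractibility of loops was used to prove undecidability for asynchronous tasks by Gafni and Koutsoupias (1999) and by Herlihy and Rajsbaum (1997). Recovering a homomorphism from the most frequent labels of a blown-up structure is familiar from the sparse incomparability lemma (see Feder and Vardi 1998). The games of Section 3 descend from the determinacy method of Marks (2016) and its finite form with identifier graphs in Brandt et al.\ (2022). There the games show that no fast algorithm exists. Here they are played against an algorithm that does exist, in order to dictate its output.

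\subsection{Continuous maps}

Bernshteyn (2023), and independently Seward, showed that solvability in $O(\log^* n)$ rounds on a Cayley graph is equivalent to the existence of a continuous equivariant map from the free part of the Bernoulli shift into the corresponding subshift of finite type. Gao, Jackson, Krohne and Seward (2018) proved that the existence of such a map is decidable for ${\bf Z}$ and undecidable for ${\bf Z}^2$. For the emptiness of subshifts of finite type the free groups side with ${\bf Z}$. Theorem 3 shows that for continuous maps they side with ${\bf Z}^2$.

\p Section 2 collects definitions and standard tools. Section 3 shows how to control the output of an algorithm, and Section 4 turns this control into the contraction of a loop. Theorems 1 and 2 are proven in Section 5. The last section treats free groups and raises two questions.

\section{Background}

\subsection{Trees and problems}

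Let $G$ be either the free product of $\Delta\geq 3$ groups of order two or the free group of rank $\Delta/2\geq 2$. Let $S$ consist of the standard generators and their inverses, so that $|S|=\Delta$. The tree $T$ has the node set $G$ and the edges $\{x,xs\}$, and $G$ acts on it from the left. A {\em half-edge} is a pair $(x,s)$. We write $B(x,t)$ for the ball of radius $t$ about $x$ and $B_t$ for $B(1,t)$. The {\em branch} of $x$ through a neighbour $y$ is the component of $T\setminus\{x\}$ containing $y$.

\p A {\em problem} consists of finite sets of labels for nodes and half-edges, a radius $\rho$, and a list of allowed labellings of $B_\rho$. A {\em solution} is a labelling of $T$ that is allowed about every node. If the list is closed under all automorphisms of the ball we have a problem {\em on $\Delta$-regular trees}. Its instances are the finite trees with all degrees equal to $1$ or $\Delta$, and the list is enforced at the nodes of distance more than $\rho$ from the leaves. An algorithm knows $n$, and the nodes have numbered ports and distinct identifiers from a polynomial range containing $\{1,\dots,n\}$.

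\p Round elimination applies to problems in {\em node-edge form}. Here only half-edges are labelled, with one list of allowed multisets for the nodes of degree $\Delta$ and one for the edges. There is a standard computable conversion to this form (see Grunau, Rozho\v{n} and Brandt 2022). A half-edge at $x$ is labelled with the isomorphism type of the labelled ball $B(x,\rho)$ with that half-edge distinguished. The labels at a node must come from a single allowed ball, and the two labels of an edge must agree on the overlap of their balls. By induction on the depth, the balls so described are the true ones. In the other direction a leaf can simulate its missing branches to a constant depth. So the conversion preserves the asymptotic complexity.

\subsection{Names and rules}

A {\em $k$-naming} of a subset of $T$ is a map to a finite set of names such that distinct nodes within distance $k$ have distinct names. If there are at least $|B_k|$ names, any $k$-naming extends greedily to all of $T$. A {\em rule} of radius $t$ determines the labels of each node $x$ and of its half-edges as one fixed function of the names of the nodes $xg$, $g\in B_t$. A problem is {\em solvable by rules} if there is a $k$ such that, for every finite set of names, some rule turns every $k$-naming of $T$ into a solution. The next lemma is essentially in Chang, Kopelowitz and Pettie (2019) and Bernshteyn (2023).

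\p {\bf Lemma A:} Assume that a problem is not solvable by rules.

\p {\bf (a)} If it is a problem on regular trees then it needs $\Omega(\log n)$ rounds.

\p {\bf (b)} Some free continuous action of $G$ on a compact zero-dimensional metric space has no continuous equivariant map to the space of solutions.

\p {\bf Proof:} A rule can convert a $k$-naming from any fixed finite set of names to one with the names $1,\dots,|B_k|$: the old names take turns, and each node chooses the least number not yet chosen within distance $k$.

\p {\bf (a)} Let an algorithm use $t$ rounds on the instances with $n$ nodes, put $k=2(t+\rho+1)$, and suppose that $|B_k|\leq n$. Convert the names and run the algorithm on $T$, with the names as identifiers and the members of $S$ as ports. Every ball of radius $t+\rho+1$ can be completed to an instance with $n$ nodes, so the result is a solution. This contradicts the assumption. Hence $|B_k|>n$, and $t=\Omega(\log n)$.

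\p {\bf (b)} Let $X_k$ be the space of $k$-namings of $T$ with $|B_k|$ names. The action on $\prod_k X_k$ is free. By compactness, a continuous equivariant map would be a rule that reads only $X_1,\dots,X_k$ for some $k$. Members of all these spaces can be produced by a rule from any $k$-naming. \done

\subsection{Loops}

There is a finitely presented group with an unsolvable word problem (Novikov 1955, Boone 1959). Fix a finite connected simplicial complex $K$ with this fundamental group. After a barycentric subdivision we can assume that pairwise adjacent vertices always span a simplex. Let $q$ be the number of vertices and $o$ a base vertex. We write $x\simeq y$ if the vertices $x$ and $y$ are equal or adjacent.

\p A {\em loop} is a sequence $w=(w_0,\dots,w_\ell)$ with $\ell\geq 1$, $w_0=w_\ell=o$ and $w_j\simeq w_{j+1}$. The set of contractible loops is recursively enumerable and undecidable. Hence {\em the non-contractible loops are not recursively enumerable}.

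\p Two distinct points of ${\bf Z}^2$ {\em touch} if they differ by at most one in each coordinate. A {\em filling} of $w$ is a map $\varphi$ from $\{0,\dots,m\}^2$ to the vertices of $K$, for some $m\geq\ell$, such that \newline
1) $\varphi(p)\simeq\varphi(p')$ whenever $p$ and $p'$ touch, \newline
2) $\varphi(0,j)=w_{\min(j,\ell)}$, and \newline
3) $\varphi=o$ on the other three sides of the square.

\p {\bf Lemma B:} A loop is contractible if and only if it has a filling.

\p {\bf Proof:} A filling sends the corners of each unit square into a simplex, so it extends to a continuous contraction.

\p Conversely, a contractible loop can be made constant by finitely many moves that insert or delete a repetition, or the middle term of three consecutive terms $x,y,z$ lying in a simplex (Spanier 1966, Section 3.6). Pad all the loops that occur with copies of $o$ to a common length. Each move is then a succession of the steps $(x,y,z)\leftrightarrow(x,x,z)$ and $(x,x,z)\leftrightarrow(x,z,z)$, the latter serving to carry a repetition to or from the end. A step replaces one interior term by an equal or adjacent vertex and leaves a loop. So the successive loops, taken as columns, satisfy 1). Pad the resulting rectangle with $o$ to a square. \done

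\subsection{Independent variables}

Let $\Omega=[0,1]^{G\times S}$, with the product measure $P$ and the shift action of $G$. Call a finite set $\Sigma\subseteq G$ {\em free} if its members have order two or infinity and the group they generate is the free product of their cyclic groups. The following estimate goes back to Kesten (1959); see Lyons and Nazarov (2011) and Backhausz, Szegedy and Vir\'ag (2015).

\p {\bf Lemma C:} Let $\Sigma$ be free, let $A,A'\subseteq\Omega$ be measurable, and let $y=\sqrt{|\Sigma|P(A)P(A')}$. Then $\sum_{\sigma\in\Sigma}P(A\cap\sigma A')\geq y(y-2)$.

\p {\bf Proof:} Let $\Gamma$ be generated by $\Sigma$. After subtracting the means from the two indicator functions, it is enough to show that $\sum_\sigma\sigma$ has norm at most $2\sqrt{|\Sigma|}$ on the functions of mean zero. These have an orthonormal basis of finite products of functions of single coordinates, and $\Gamma$ permutes this basis with finite stabilizers. The span of each orbit therefore embeds in $\ell^2(\Gamma)$, and we can work there.

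\p Let $Q_\sigma$ be the projection onto the reduced words that begin with $\sigma$. Then $\sigma=Q_\sigma\sigma+\sigma Q_{\sigma^{-1}}$. As $\sigma$ varies, the first terms have orthogonal ranges, and so do the adjoints of the second terms. Each of the two sums thus has norm at most $\sqrt{|\Sigma|}$. \done

\subsection{Graphs of large girth}

We need a variant of the random construction of Erd\H{o}s (1959).

\p {\bf Lemma D:} For all positive integers $k,N,C$ there is a finite non-empty simple graph $W$ of girth greater than $k$, with each end of each edge coloured from $\{1,\dots,N\}$, such that \newline
{\bf (a)} ends of all colours occur at every vertex, and \newline
{\bf (b)} in any partition of the vertices into at most $C$ classes, some class contains for every pair $(j,j')$ an edge with ends coloured $j$ and $j'$.

\p {\bf Proof:} Put $\delta=1/(2(N+C))$. On $n$ vertices choose each edge independently with probability $n^{-1+1/(2k)}$, and colour its ends uniformly at random. The expected number of cycles of length at most $k$ is at most $k\sqrt n$. A given set of at least $\delta n$ vertices lacks an edge coloured $(j,j')$ with probability at most $\exp(-c\,n^{1+1/(2k)})$, for some constant $c>0$. So for large $n$ there is an outcome with fewer than $\delta n$ short cycles in which every set of at least $\delta n$ vertices contains edges of all colour pairs.

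\p Delete a vertex from each short cycle. Then delete, one at a time and as long as possible, a vertex that lacks some colour in the remaining graph. The vertices deleted for lack of $j$ span no edge coloured $(j,j)$, so there are fewer than $\delta n$ of them. At least $n-(N+1)\delta n\geq n/2$ vertices remain. They satisfy (a), and they satisfy (b) because $n/(2C)\geq\delta n$. \done

\section{Dictating the output}

Throughout this section we fix a problem that is solvable by rules, with the distance $k\geq 1$, and whose solutions always include a maximal independent set $I$ of $T$. We will choose the names so that $I$ carries a message.

\p Put $N=\Delta|B_k|$ and $C=\Delta N^2$, and take $W$ from Lemma D. Its vertices are called {\em pools}. A {\em decoration} of a subtree gives to each of its nodes a pool, and to each of the $\Delta$ half-edges of that node a colour from $\{1,\dots,N\}$. A {\em block} is a maximal connected set of nodes with the same pool. We require of every decoration that

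\p (D1) if $z$ and $zs$ have different pools, these are joined in $W$ by an edge whose respective ends have the colours of $(z,s)$ and $(zs,s^{-1})$;

\p (D2) distinct half-edges whose nodes lie in one block and within distance $k$ have distinct colours.

\p The name of a node is its pool together with the colours of its half-edges. There are more than $|B_k|$ names. Fix a rule for this set of names, of radius $t\geq 1$.

\p {\bf Lemma 1:} Every decoration is a $k$-naming.

\p {\bf Proof:} Consider the path between two distinct nodes within distance $k$. If it stays in one block, apply (D2). Otherwise by (D1) its successive pools form a walk in $W$ of length between $1$ and $k$. By (D2) this walk leaves each intermediate pool by an end whose colour differs from that of the end by which it arrived. So it never turns back, and by the girth of $W$ its first and last pools differ. \done

\p Let $s\in S$. An {\em opening} for $s$ is a decoration with a single pool of a subtree of $B_t$ that contains $1$ but neither $s$ nor $s^{-1}$. Each opening defines a game on $B_t$ between two players. The Guard owns the branches of $1$ through $s$ and $s^{-1}$ (only one branch if $s=s^{-1}$), and the Opponent owns the rest.

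\p At the start of a round the {\em frontier} consists of the undecorated nodes that are adjacent to decorated ones. First the Guard and then the Opponent places a new block at every frontier node $z$ that he or she owns. This means decorating a subtree of undecorated nodes of $B_t$ containing $z$, subject to (D1) and (D2), with a single pool different from that of the decorated neighbour of $z$. The choices at different frontier nodes do not constrain each other. By Lemma D(a) the block $\{z\}$ can always be placed.

\p After at most $t$ rounds all of $B_t$ is decorated, and the Guard wins if the rule declares that $1\notin I$. The game is finite, so one of the players has a winning strategy.

\p {\bf Lemma 2:} There is a pool $\pi$ such that the Guard has a winning strategy for every $s$ and every opening for $s$ with the pool $\pi$.

\p {\bf Proof:} Suppose not. For every pool choose an $s$ and an opening won by the Opponent, and classify the pool by $(s,j,j')$, where $j$ and $j'$ are the colours of $(1,s)$ and $(1,s^{-1})$. By Lemma D(b), some class $(s,j,j')$ contains two pools joined by an edge with ends coloured $j$ and $j'$. Put the opening of the first at $x=1$ and the translate of the opening of the second at $y=s$. They lie on opposite sides of the edge $\{x,y\}$ and together form a decoration. Call this stage $0$.

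\p We play the game on $B(x,t)$ and the game on $B(y,t)$ together. Stage $i\geq 1$ on the side of $x$ is produced by round $i$ of the game at $x$. In the branch through $y$ the Guard copies the blocks of stage $i-1$ from the side of $y$, intersected with $B(x,t)$. In her other branch, if she has one, she moves arbitrarily. The Opponent answers by his winning strategy. Stage $i$ on the side of $y$ is produced symmetrically, with the branch of $y$ through $ys^{-1}=x$ used for copying.

\p On the side of $y$ the ball $B(x,t)$ is contained in $B(y,t)$, and vice versa, so the copied blocks form complete legal moves. We end with a decoration of $B(x,t)\cup B(y,t)$ for which the rule puts both $x$ and $y$ in $I$. By Lemma 1 it extends to a $k$-naming of $T$, contradicting the independence of $I$. \done

\p Fix this pool $\pi$ and a winning strategy for each of its games. A {\em background} is a colouring of all half-edges of $T$ from $\{1,\dots,N\}$ in which distinct half-edges with nodes within distance $k$ have distinct colours. Given a subtree $M$, to {\em guard} a node $x\in M$ is to choose an $s_x\in S$ with $xs_x\notin M$ and $xs_x^{-1}\notin M$.

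\p {\bf Lemma 3:} To every background, subtree $M$ and choice of guarded nodes one can assign a $k$-naming of $T$ for which no guarded node is in $I$. The labels that the rule produces at a node $x\in M$ are a translation invariant function of these data within a bounded distance of $x$.

\p {\bf Proof:} Decorate $M$ with the pool $\pi$ and the background colours. We decorate the nodes within distance $t$ of $M$ in $t$ rounds, working in all the branches that leave $M$ at once. In the branches of a guarded node $x$ through $xs_x$ and $xs_x^{-1}$ we follow the Guard's strategy for the game on $B(x,t)$ with the opening $M\cap B(x,t)$. In all other branches we place one-node blocks, taking the first legal name in a fixed order.

\p If a node of $B(x,t)$ lies in a branch that leaves $M$ at $x'$, then it lies in $B(x',t)$. Therefore the blocks placed during a round outside the branches owned by the Guard at $x$, intersected with $B(x,t)$, are a complete legal move of the Opponent in the game at $x$. The Guard moves first in each round, so she needs to know only the earlier rounds, and the simultaneous play is well defined. She wins all the games.

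\p By Lemma 1 we can extend the names to a $k$-naming of $T$, and the labels on $M$ do not depend on how this is done. By induction, the moves of round $i$ in the branches at $x$ depend only on the data within distance $it$ of $x$. So the labels at $x$ depend only on the data within distance $t(t+1)$. \done

\p Define the {\em bit} of a directed edge $(y,x)$ to be $1$ if $x$ has a neighbour other than $y$ in $I$, and $0$ otherwise.

\p {\bf Lemma 4:} To every background, subtree $M$ and prescription of bits for the edges directed out of $M$ one can assign a solution that has the prescribed bits. Its labels at a node $x\in M$ are a translation invariant function of these data within a bounded distance of $x$.

\p {\bf Proof:} We enlarge $M$ beyond each edge $(y,x)$ that leaves it. The children of a node are its neighbours farther from $M$.

\p If the bit is to be $0$, add $x$ and its children, and guard the children.

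\p If the bit is to be $1$, choose $s$ with $y\notin\{xs,xs^{-1}\}$ and a child $z\notin\{xs,xs^{-1}\}$ of $x$. Add $x$, $z$ and the children of $z$. Guard $x$ by $s$, and guard the children of $z$.

\p For both kinds of group $G$ these choices exist and a leaf of a subtree can be guarded. We make all choices by a fixed order on $S$, and apply Lemma 3. In the first case no child of $x$ is in $I$. In the second case no neighbour of $z$ is in $I$, so $z\in I$ by maximality. \done

\section{Filling a loop}

A {\em reading} is a translation invariant procedure of bounded radius that turns any set $I\subseteq T$ into a forest $H$ and two subsets $U_1,U_2$ of its vertices. The vertices of $H$ are nodes of $T$, called {\em stations}, and adjacent stations lie within a bounded distance in $T$. For each end of each edge of $H$ the reading also reserves a separate half-edge on the connecting path in $T$. There the station at that end records whether it {\em waives} the edge. Two readings will be defined in Sections 5 and 6.

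\p Fix a reading and an integer $b\geq 1$. For a loop $w=(w_0,\dots,w_\ell)$ the problem $\Pi_w$ asks for a maximal independent set $I$. It asks further, at every station $x$ of the resulting forest, for a vertex $h(x)$ of $K$, a counter $c(x)\in\{0,\dots,\ell\}$, two {\em claims} $\beta_1(x),\beta_2(x)\in\{0,1\}$, and a set of waived edges. The conditions are the following, with neighbours taken in $H$.

\p (1) $c(x)=0$ if and only if $x\in U_2$. For $x\notin U_2$ and $1\leq j<\ell$, we have $c(x)\leq j$ if and only if more than $b$ neighbours $y$ have $c(y)<j$.

\p (2) If $\beta_i(x)=1$ and $x\notin U_i$ then more than $b$ neighbours $y$ have $\beta_i(y)=1$.

\p (3) If $x\in U_1$ then $h(x)=w_{c(x)}$. If $x\in U_2$, or if one of the claims of $x$ is $0$, then $h(x)=o$.

\p (4) A station waives at most $2b$ edges. If neither end of an edge $\{x,y\}$ waives it then $h(x)\simeq h(y)$.

\p These conditions have bounded radius, and $\Pi_w$ is computable from $w$.

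\p {\bf Lemma 5:} Given $I$, the remaining labels can be found in $O(\log n)$ rounds on an instance with $n$ nodes. If $w$ is contractible they can be found by a procedure of bounded radius that uses no identifiers.

\p {\bf Proof:} Let $Z_i^0=U_i$, and obtain $Z_i^{j+1}$ from $Z_i^j$ by adding the stations with more than $b$ neighbours in $Z_i^j$. Let $d_i(x)$ be the least $j$ with $x\in Z_i^j$, or $\infty$ if there is none. For $x\notin U_i$ and $j\geq 1$, we have $d_i(x)\leq j$ if and only if more than $b$ neighbours $y$ have $d_i(y)<j$. Hence $c=\min(d_2,\ell)$ satisfies (1), and for every $m$ the indicator function of $d_i<m$ satisfies (2). For fixed $m$ the function $\min(d_i,m)$ has bounded radius.

\p For the first statement let $\beta_1$ indicate $U_1$, let $\beta_2$ indicate $d_2<\ell$, and let $h(x)$ be $w_{c(x)}$ on $U_1$ and $o$ elsewhere. Then (3) holds. As in Barenboim and Elkin (2010), remove repeatedly all stations of degree at most two, each of them waiving its remaining edges. Every repetition removes at least half of the forest. In the end all edges are waived, and (4) holds.

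\p For the second statement let $\varphi$ be a filling of side $m$. Put $e_i=\min(d_i,m)$, let $\beta_i$ indicate $e_i<m$, and let $h(x)=\varphi(e_1(x),e_2(x))$. The boundary values of $\varphi$ give (3). Let $x$ waive its edge to $y$ when $e_i(y)\leq e_i(x)-2$ for some $i$. For each $i$ there are at most $b$ such $y$, since otherwise $d_i(x)\leq e_i(x)-1$. The ends of an edge that is not waived are sent by $(e_1,e_2)$ to equal or touching points, and this gives (4). \done

\p For the converse we need a reading in which we can display a large tree. If $\Gamma$ is a subgroup of $G$, a {\em plan} declares each $x\in\Gamma$ present or absent, and for a present $x$ declares to which of $U_1$ and $U_2$ it belongs. The reading is {\em faithful} for $b$ if there are

\p (F1) a free set $\Sigma$ with $|\Sigma|\geq 128\,bq^2$, generating a subgroup $\Gamma$,

\p (F2) a $\Gamma$-invariant subtree $M\supseteq\Gamma$, and

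\p (F3) a $\Gamma$-equivariant map from plans to prescriptions of bits for the edges leaving $M$, each bit depending on the plan at only one fixed point,

\p such that the following holds whenever $I$ has the bits prescribed for a plan. The stations in $\Gamma$ are the present points, and they belong to $U_1$ and $U_2$ as planned. Two of them, $x$ and $y$, are adjacent in $H$ if and only if $x^{-1}y\in\Sigma\cup\Sigma^{-1}$. Each of them has fewer than $b$ neighbours in $H$ outside $\Gamma$.

\p Nothing is assumed about these outside neighbours. The thresholds in (1) and (2) are there to make them harmless.

\p {\bf Lemma 6:} If the reading is faithful for $b$ and $\Pi_w$ is solvable by rules, then $w$ is contractible.

\p {\bf Proof:} We obtain a random background from $\omega\in\Omega$ by colouring the half-edges greedily in the order of increasing $\omega$. A half-edge conflicts with fewer than $N$ others, so $N$ colours suffice. The probability that a decreasing chain of $j$ conflicts starts at a given half-edge is at most $N^j/j!$. So the colouring is defined almost surely, and it is measurable and equivariant.

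\p By Lemma 4, a plan and $\omega$ now determine a solution. Its labels on $M$ are measurable in $\omega$ and equivariant under $\Gamma$. They include the waivers of all edges of $H$ between points of $\Gamma$. There is an $L$, independent of $\omega$, such that the labels at the node $1$ depend on the plan only at the words of length at most $L$ in $\Sigma\cup\Sigma^{-1}$.

\p The touching pairs of ${\bf Z}^2$ split into eight perfect matchings, two for each of the four directions. Regard each matching $\mu$ as an involution of ${\bf Z}^2$. Divide $\Sigma$ into eight sets $\Sigma_\mu$ of at least $16bq^2$ elements each. Letting the members of $\Sigma_\mu$ act as $\mu$ defines a right action $p\mapsto p\cdot x$ of $\Gamma$ on ${\bf Z}^2$. For $p\in{\bf Z}^2$ let $\iota_p$ be the plan in which every point is present, and $x\in U_i$ exactly when the $i$th coordinate of $p\cdot x$ is zero.

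\p Let $h_p(\omega)$ be the value of $h(1)$ for the plan $\iota_p$, and let $\varphi(p)$ be a most probable value of $h_p$. We show that $\varphi$ is a filling of side $m=\max(\ell,L+1)$, and then Lemma B finishes the proof.

\p {\bf The near sides:} If $p_2=0$ then $1\in U_2$, and $h_p=o$ by (3).

\p Call the absolute value of the second coordinate of $p\cdot x$ the height of $x$. We claim for $j<\ell$ and $x\in\Gamma$ that $c(x)\leq j$ if and only if the height of $x$ is at most $j$. For $j=0$, and for points of height zero, this is the first part of (1). A point of height between $1$ and $j$ has more than $b$ neighbours in $\Gamma$ of height below $j$. A point of greater height has none, and it has fewer than $b$ neighbours outside $\Gamma$. So the claim follows from (1) by induction on $j$. For $p=(0,j)$ with $j\geq 0$ we get $1\in U_1$ and $c(1)=\min(j,\ell)$, hence $h_p=w_{\min(j,\ell)}$.

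\p {\bf The far sides:} This step resembles the alienated extension. Let $p_i=m$. Define a second plan that follows $\iota_p$ on the words of length at most $L$ and declares all other points absent. It gives the same labels at the node $1$. As $m>L$, none of its present points is in $U_i$.

\p In the solution for the second plan, consider the set of present $x\in\Gamma$ with $\beta_i(x)=1$. By (2), each member has at least $(b+1)-(b-1)=2$ neighbours in this set. A finite subset of a forest with this property is empty. Therefore $\beta_i(1)=0$, and $h_p=o$ by (3).

\p {\bf The interior:} Let $p$ and $p'=\mu(p)$ touch. Let $A$ be the event $h_p=\varphi(p)$ and $A'$ the event $h_{p'}=\varphi(p')$. Both have probability at least $1/q$. For $\sigma\in\Sigma_\mu$, translation by $\sigma^{-1}$ turns $\iota_p$ into $\iota_{p'}$. So for the plan $\iota_p$ we have $h(\sigma)=h_{p'}(\sigma^{-1}\omega)$.

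\p Apply Lemma C to $\Sigma_\mu$, for which $y\geq 4\sqrt b$. The expected number of $\sigma\in\Sigma_\mu$ with $h(1)=\varphi(p)$ and $h(\sigma)=\varphi(p')$ is
$$\sum_{\sigma\in\Sigma_\mu}P(A\cap\sigma A')\ \geq\ y(y-2)\ \geq\ y^2/2\ \geq\ 8b.$$
The station $1$ waives at most $2b$ of the edges $\{1,\sigma\}$. The probability that $\sigma$ waives $\{1,\sigma\}$ equals the probability that $1$ waives $\{1,\sigma^{-1}\}$ for the plan $\iota_{p'}$, and these probabilities sum to at most $2b$. Since $8b>4b$, with positive probability some edge that is not waived carries the values $\varphi(p)$ and $\varphi(p')$. By (4), $\varphi(p)\simeq\varphi(p')$. \done

\section{Regular trees}

We can now aim at {\bf Theorem 1:} For every $\Delta\geq 3$ one can compute from a loop $w$ a problem without inputs on $\Delta$-regular trees, in node-edge form, whose complexity is $O(\log^* n)$ if $w$ is contractible and $\Theta(\log n)$ if it is not. Consequently solvability in $O(\log^* n)$ rounds is undecidable, and the problems that need $\Omega(\log n)$ rounds are not recursively enumerable.

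\p What is missing is a faithful reading that uses only the graph structure of the tree. It will depend on two constants $R$ and $r$.

\p A directed edge is {\em $r$ steps ahead} of a directed edge $f$ if it is the last edge of a path of $r+1$ edges that begins with $f$. (Paths never turn back.) Let $z(f)$ be the number of edges $r$ steps ahead of $f$ whose bit is $0$, and call $f$ {\em marked} if $z(f)\leq 3$. A station is a node with exactly one marked outgoing edge $f$. It belongs to $U_1$ if $z(f)\in\{1,3\}$ and to $U_2$ if $z(f)\in\{2,3\}$. Two stations are adjacent in $H$ if \newline
1) their distance is $2R+1$, \newline
2) the path between them leaves neither of them by its marked edge, and \newline
3) they are the only stations at distance exactly $R$ from the middle edge of this path.

\p Here the distance from an edge is the distance from its nearer end. By 3), an edge of the tree is the middle of at most one edge of $H$. Its two half-edges record the waivers. These definitions make sense on finite trees too.

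\p {\bf Lemma 7:} For every $I$ the graph $H$ is a forest.

\p {\bf Proof:} Choose a root of the tree. Adjacent stations have different depths, their distance being odd. From the deeper one the path rises for at least $R+1$ steps. So the deeper station determines the middle edge, and by 3) it determines the other station. Thus no station has two neighbours of smaller depth, as the deepest station of a cycle would. \done

\p Let $G$ be the free product of $\Delta$ groups of order two, and let $R\geq 4$ be even. Fix $s_0\in S$, and let $F$ be the set of words of length at most $R$ that do not begin with $s_0$. There are $(\Delta-1)^{R+1}$ edges $(e,es)$ that lead from a word $e\in F$ of length $R$ to a word of length $R+1$. Choose one of them, $(u,u')$, and call it the {\em stub}. Call the others {\em gates}.

\p To a gate $(e,es)$ belongs the involution $ese^{-1}$, which exchanges the two sides of the gate. The outer sides of the gates are disjoint. So by the ping-pong argument these involutions form a free set, generating a group $\hat\Gamma$, and the {\em pieces} $\gamma F$, $\gamma\in\hat\Gamma$, are disjoint. The pieces are joined through the translates of the gates into a subtree $M_0$. We call $\gamma$ the centre of $\gamma F$, and we speak of gates and stubs in all pieces. The edges leaving $M_0$ are the stubs and the edges $(\gamma,\gamma s_0)$. Every node of $M_0$ has at least two neighbours in $M_0$.

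\p Let $\Sigma$ consist of the involutions of the gates $(e,es)$ of $F$ for which the distance from $e$ to $u$ exceeds $R$, and let $\Gamma$ be the group it generates. Together with the stub, the other gates number $(\Delta-1)^{R/2+1}$. Put $b=(\Delta-1)^{R/2+1}+1$, and fix $R$ so large that
$$|\Sigma|=(\Delta-1)^{R+1}-(b-1)\ \geq\ 128\,bq^2 .$$

\p {\bf Lemma 8:} There is an $r\geq 2$ such that every directed edge within $M_0$ has at least four stubs $r$ steps ahead of it.

\p {\bf Proof:} Choose $s_1\neq s_0$ such that $u$ does not begin with $s_1$. Call a gate $(e,es)$ of $F$, and each of its translates, {\em remote} if $e$ begins with $s_1$. Any directed edge within $M_0$ can be continued so as to cross a gate within $2R+1$ steps. If this gate is not remote, a further $2R+1$ steps through the next centre take us across a remote one.

\p A path that has just entered a piece by a remote gate can cross another remote gate in exactly three steps, and also in exactly five: it goes one or two steps toward the centre and returns by a different route. It can instead cross the stub in exactly $2R+1$ steps, by way of the centre. Every large integer has at least four representations $3i+5j$ with $i,j\geq 0$. Different representations give different paths, and in a tree these end in different stubs. So every large $r$ will do. \done

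\p Fix such an $r$. The constants $R$, $r$ and $b$ do not depend on $w$.

\p {\bf Lemma 9:} This reading is faithful for $b$.

\p {\bf Proof:} Obtain $M$ from $M_0$ by adding, for each centre $\gamma$, the nodes within distance $r$ of $\gamma$ in its branch through $\gamma s_0$. The edges leaving $M$ are the stubs and, for each $\gamma$, the $(\Delta-1)^r\geq 4$ edges that are $r$ steps ahead of $f_\gamma=(\gamma,\gamma s_0)$. Give the bit $0$ to all stubs. Using a fixed order on the edges ahead of $f_1$ and its translates, prescribe the other bits as follows. If $\gamma\in\Gamma$ is present, $z(f_\gamma)$ is the number in $\{0,1,2,3\}$ that encodes its planned memberships. For all other centres $z(f_\gamma)=4$. Then (F1), (F2) and (F3) hold.

\p Let $I$ have these bits. By Lemma 8 no edge within $M_0$ is marked. So a centre is a station exactly when it is a present point of $\Gamma$, and then it has the planned memberships. Any other station is a translate $\gamma u$ or lies outside $M_0$.

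\p Centres of adjacent pieces have distance $2R+1$, and other pairs of centres are farther apart. As $\Gamma$ is a free factor of $\hat\Gamma$, two stations $x,y\in\Gamma$ can be adjacent only if $x^{-1}y\in\Sigma$.

\p For the converse we may translate and assume that $1$ and $\sigma=ese^{-1}\in\Sigma$ are present. The path between them lies in $M_0$ and has the middle edge $\{e,es\}$, so we need to check only 3). The folding $\gamma v\mapsto v$ of $M_0$ onto $F$ does not increase distances, and it sends both $e$ and $es$ to $e$. Hence all translates of $u$ are at distance more than $R$ from the middle edge. So are all centres other than $1$ and $\sigma$, because another piece can be entered only at distance $R$ from its centre. Finally, a node outside $M_0$ is reached only after passing a centre or a translate of $u$, so it too is at distance more than $R$. This proves 3).

\p By 2), the middle of any edge of $H$ at the station $1$ is a gate or the stub of $F$. If it is the gate of some $\sigma\in\Sigma$, then by the same distance estimates the other station can only be $\sigma$. Each of the remaining $b-1$ edges accounts for at most one neighbour. \done

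\p {\bf Proof of Theorem 1:} With this reading $\Pi_w$ is a problem on $\Delta$-regular trees. A maximal independent set can be found in $O(\log^* n)$ rounds (Linial 1992). So Lemmas 5 and 7 give the upper bound $O(\log n)$ for every $w$, and $O(\log^* n)$ for contractible $w$. If $w$ is not contractible then by Lemmas 6 and 9 the problem is not solvable by rules, and by Lemma A it needs $\Omega(\log n)$ rounds. Now convert $\Pi_w$ to node-edge form, and recall that the non-contractible loops are not recursively enumerable. \done

\p We return to round elimination. A {\em fixed point certificate} for a problem $\Pi$ in node-edge form is another such problem $\Pi'$, together with the finite tables showing that \newline
1) solutions of $\Pi$ can be turned into solutions of $\Pi'$ without communication, \newline
2) round elimination turns $\Pi'$ into a problem equivalent to $\Pi'$ without communication, and \newline
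3) $\Pi'$ is non-trivial, meaning that it cannot be solved in zero rounds in the port numbering model.

\p We use only two facts about certificates, so the differences between the versions in the literature do not matter. First, a certificate is a finite object whose correctness can be checked by an algorithm. Second, a problem with a certificate needs $\Omega(\log n)$ rounds (see Balliu, Brandt, Kuhn and Olivetti 2022, and Balliu, Brandt, Gabsdil, Olivetti and Suomela 2026).

\p {\bf Theorem 2:} For every $\Delta\geq 3$ there is a problem without inputs on $\Delta$-regular trees that has complexity $\Theta(\log n)$ and no fixed point certificate. More generally, every sound and recursively enumerable system of proofs of $\Omega(\log n)$ lower bounds fails for the problems of infinitely many non-contractible loops.

\p {\bf Proof:} The loops whose problem from Theorem 1 has a proof in the system form a recursively enumerable set. By soundness they are all non-contractible. If only finitely many non-contractible loops were missing from this set, then the non-contractible loops would be recursively enumerable. \done

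\p In particular it does not help to allow a constant number of rounds in the relaxation, or to add determinacy arguments to round elimination.

\p {\bf Corollary 1:} For every $\Delta\geq 3$ it is undecidable whether a problem without inputs on $\Delta$-regular trees has randomized complexity $O(\log^* n)$.

\p {\bf Proof:} A locally checkable problem of randomized complexity $O(\log^* n)$ also has deterministic complexity $O(\log^* n)$ (Chang, Kopelowitz and Pettie 2019). Apply Theorem 1. \done

\section{Free groups and randomness}

For a countably infinite group $\Lambda$, the {\em free part} of $\{0,1\}^\Lambda$ is the set of points with trivial stabilizer under the shift. We use the following theorem of Bernshteyn (2023), also due to Seward. The free part has a continuous equivariant map into a subshift of finite type $Y$ if and only if every free continuous action of $\Lambda$ on a zero-dimensional Polish space has one.

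\p {\bf Theorem 3:} Let $\Lambda$ be a finitely generated group with a non-abelian free subgroup. It is undecidable whether the free part of $\{0,1\}^\Lambda$ has a continuous equivariant map into a subshift given by a finite list of forbidden patterns.

\p {\bf Proof:} Fix a free subgroup $G$ of $\Lambda$ with a basis $\Sigma\cup\{a_1,a_2,a_3\}$, where $|\Sigma|=128q^2$. We define a reading on the tree of $G$. A node $x$ is a station if the bit of $(x,xa_3)$ is $1$, and a station $x$ is in $U_i$ if the bit of $(x,xa_i)$ is $1$. The stations $x$ and $x\sigma$ are adjacent for $\sigma\in\Sigma$, with the waivers recorded on the edge between them. This reading is faithful for $b=1$: take $M=\Gamma$, prescribe the three bits at each point by the plan, and give the bit $0$ to the other edges leaving $M$.

\p The patterns forbidden by $\Pi_w$ define a subshift $Y_w$ over $\Lambda$. These patterns are supported in $G$. So a $\Lambda$-space has a continuous $\Lambda$-equivariant map into $Y_w$ if and only if it has a continuous $G$-equivariant map to the solutions of $\Pi_w$.

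\p Let $w$ be contractible, and let $\Lambda$ act freely and continuously on a zero-dimensional Polish space. Call two points adjacent if a member of $S$ takes one to the other. Partition the space into countably many clopen independent sets, and go through them in order, adding to $I$ every point with no neighbour already in $I$. The result is a clopen maximal independent set. Lemma 5 supplies the other labels continuously.

\p Let $w$ be non-contractible. By Lemma 6 and Lemma A there is a free compact zero-dimensional $G$-space $X$ with no continuous equivariant map to the solutions. The induced $\Lambda$-space is a disjoint union of countably many copies of $X$. It is free, zero-dimensional and Polish, and it contains $X$ as a $G$-invariant subspace. So it has no map into $Y_w$, and by the theorem quoted above neither does the free part. \done

\p One boundary in the classification on regular trees is beyond our method. The namings built in Section 3 are very special, and a randomized algorithm may be able to ignore them.

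\p {\bf Question 1:} For problems without inputs on regular trees, can one decide between the randomized complexities $\Theta(\log\log n)$ and $\Theta(\log n)$?

\p Also, the proof of Theorem 2 does not single out a counterexample, and the problems $\Pi_w$ have a vast number of labels.

\p {\bf Question 2:} How few labels can a problem on $3$-regular trees have, if it needs $\Omega(\log n)$ rounds and has no fixed point certificate?

\section{References}
\begin{description}
\item[arXiv:2612.12370 (2026),] ``Constant-Time Solvability of Locally Checkable Problems on Trees Is Undecidable, and So Is the Solvability of Synchronous Byzantine Tasks with Five Processes," preprint.
\item[Backhausz, \'A., Szegedy, B. and Vir\'ag, B. (2015),] ``Ramanujan Graphings and Correlation Decay in Local Algorithms," Random Structures and Algorithms 47.
\item[Balliu, A., et al. (2021),] ``Locally Checkable Problems in Rooted Trees," PODC 2021, arXiv:2102.09277.
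\item[Balliu, A., Brandt, S., Chang, Y.-J., Olivetti, D., Studen\'y, J. and Suomela, J. (2022),] ``Efficient Classification of Locally Checkable Problems in Regular Trees," DISC 2022, arXiv:2202.08544.
\item[Balliu, A., Brandt, S., Gabsdil, O., Olivetti, D. and Suomela, J. (2026),] ``On the Universality of Round Elimination Fixed Points," SODA 2026.
\item[Balliu, A., Brandt, S., Kuhn, F. and Olivetti, D. (2022),] ``Distributed $\Delta$-Coloring Plays Hide-and-Seek," STOC 2022.
\item[Barenboim, L. and Elkin, M. (2010),] ``Sublogarithmic Distributed MIS Algorithm for Sparse Graphs Using Nash-Williams Decomposition," Distributed Computing 22.
\item[Bernshteyn, A. (2023),] ``Probabilistic Constructions in Continuous Combinatorics and a Bridge to Distributed Algorithms," Advances in Mathematics 415.
\item[Boone, W. (1959),] ``The Word Problem," Annals of Mathematics 70.
\item[Brandt, S. (2019),] ``An Automatic Speedup Theorem for Distributed Problems," PODC 2019.
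\item[Brandt, S., Chang, Y.-J., Greb\'{\i}k, J., Grunau, C., Rozho\v{n}, V. and Vidny\'anszky, Z. (2022),] ``Local Problems on Trees from the Perspectives of Distributed Algorithms, Finitary Factors, and Descriptive Combinatorics," ITCS 2022.
\item[Chang, Y.-J. (2020),] ``The Complexity Landscape of Distributed Locally Checkable Problems on Trees," DISC 2020, arXiv:2009.09645.
\item[Chang, Y.-J., Kopelowitz, T. and Pettie, S. (2019),] ``An Exponential Separation between Randomized and Deterministic Complexity in the LOCAL Model," SIAM Journal on Computing 48.
\item[Chang, Y.-J. and Pettie, S. (2019),] ``A Time Hierarchy Theorem for the LOCAL Model," SIAM Journal on Computing 48.
\item[Erd\H{o}s, P. (1959),] ``Graph Theory and Probability," Canadian Journal of Mathematics 11.
\item[Feder, T. and Vardi, M. (1998),] ``The Computational Structure of Monotone Monadic SNP and Constraint Satisfaction," SIAM Journal on Computing 28.
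\item[Gafni, E. and Koutsoupias, E. (1999),] ``Three-Processor Tasks Are Undecidable," SIAM Journal on Computing 28.
\item[Gao, S., Jackson, S., Krohne, E. and Seward, B. (2018),] ``Continuous Combinatorics of Abelian Group Actions," arXiv:1803.03872.
\item[Grunau, C., Rozho\v{n}, V. and Brandt, S. (2022),] ``The Landscape of Distributed Complexities on Trees and Beyond," PODC 2022, arXiv:2202.04724.
\item[Herlihy, M. and Rajsbaum, S. (1997),] ``The Decidability of Distributed Decision Tasks," STOC 1997.
\item[Kesten, H. (1959),] ``Symmetric Random Walks on Groups," Transactions of the American Mathematical Society 92.
\item[Linial, N. (1992),] ``Locality in Distributed Graph Algorithms," SIAM Journal on Computing 21.
\item[Lyons, R. and Nazarov, F. (2011),] ``Perfect Matchings as IID Factors on Non-Amenable Groups," European Journal of Combinatorics 32.
\item[Marks, A. (2016),] ``A Determinacy Approach to Borel Combinatorics," Journal of the American Mathematical Society 29.
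\item[Naor, M. and Stockmeyer, L. (1995),] ``What Can Be Computed Locally?," SIAM Journal on Computing 24.
\item[Novikov, P. S. (1955),] ``On the Algorithmic Unsolvability of the Word Problem in Group Theory," Trudy Mat. Inst. Steklov 44.
\item[Simon, R. S. (2011),] ``Locally Finite Knowledge Structures," arXiv preprint.
\item[Spanier, E. (1966),] {\em Algebraic Topology}, McGraw-Hill.
\end{description}

\end{document}
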